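\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\title{Yang--Mills Energy and Harmonic Spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tA}{{\tilde A}}
\newcommand{\tE}{{\tilde E}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\lVert{#1}\right\rVert}
\newcommand{\pair}[2]{\left\langle{#1},{#2}\right\rangle}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
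\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\begin{abstract}
  For a unitary connection on $S^4$, the index theorem equates the difference between the numbers of positive and negative harmonic spinors with the difference between the self-dual and anti-self-dual Yang--Mills energies. We prove that each of the two numbers is at most the corresponding energy, for every connection in every rank. Equality holds exactly for direct sums of an instanton and an anti-instanton. The proof replaces a connection that has $N$ harmonic spinors with a connection on a larger bundle that has the same anti-self-dual curvature and exactly $N$ fewer units of self-dual energy. As a consequence, we compute the min-max value of the Yang--Mills functional on every homology class of the space of framed connections over $S^4$, once the rank is large compared with the degree and the charge. Each value is an explicit integer and is attained at a smooth Yang--Mills connection. We also show that the sharp constant persists asymptotically on every closed oriented Riemannian four-manifold.
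\end{abstract}

\maketitle

\section{Introduction}
This article determines how much Yang--Mills energy a connection needs in order to carry a given number of solutions of the Dirac equation. Let $A$ be a unitary connection on a Hermitian vector bundle over the round sphere $S^4$. Split its energy into a self-dual part $\E^+(A)$ and an anti-self-dual part $\E^-(A)$, in units in which the basic instanton has energy one. The Atiyah--Singer theorem for the coupled Dirac operators reads
\begin{equation}\label{index}
  \dim\ker D_A^+-\dim\ker D_A^-=\E^+(A)-\E^-(A).
\end{equation}
This formula gives no upper bound for either kernel, and Atiyah and Jones \cite{aj78} showed that the kernels become arbitrarily large on a fixed $SU(2)$-bundle. Our main result, Theorem \ref{spheretheorem}, is that \eqref{index} is the difference of two sharp inequalities,
\begin{equation}\label{main}
  \dim\ker D_A^+\le\E^+(A),\qquad\dim\ker D_A^-\le\E^-(A).
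\end{equation}
The connection is not assumed to satisfy any equation. Equality holds if and only if $A$ is the direct sum of a self-dual and an anti-self-dual connection. In Theorem \ref{generaltheorem}, we show that on an arbitrary closed oriented Riemannian four-manifold the same inequalities hold up to a factor $1+\epsilon$ and an additive constant.

Our motivation is the Morse theory of the Yang--Mills functional. Following the harmonic map work of Colding and Minicozzi \cite{cm08}, Berchenko-Kogan \cite{bk18} introduced a replacement procedure that lowers the energy of a compact family of connections without changing its homotopy class. The Yang--Mills flow does the same. The basic question about any such procedure is how far down a given homology class can be pushed, that is, what its min-max value, or \emph{width}, is. Taubes \cite{t88} built a framework for this min-max problem, but the values themselves are hard to reach: energy can concentrate, and there are critical points that are not self-dual \cite{ssu89,ss91}. On a bundle of charge $k\ge0$ over $S^4$, Dayaprema and Waldron \cite{dw24} proved that the connections of energy less than $k+2$ retract onto the instantons, and Waldron and Yin \cite{wy26} studied the $SU(2)$ critical points just above that level.

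In Theorem \ref{widththeorem}, we compute all of the widths in the stable range of ranks. In that range the cohomology of the space of framed connections has a basis indexed by partitions. We show that the width of a nonzero homology class is exactly $k+2j$, where $j$ is the largest number such that the class pairs nontrivially with a partition containing a $(k+j)\times j$ rectangle. The width is attained at a smooth Yang--Mills connection. The lower bound holds in every rank, and it is where \eqref{main} is used: topology forces the family to contain a connection with $j$ negative harmonic spinors, and \eqref{main} gives their exact cost.

Two kinds of bounds for the kernel were known. The Cwikel--Lieb--Rozenblum inequality for bundles \cite{bb90,gks20} gives $\dim\ker D_A^\pm\le C\,\E^\pm(A)$ with a constant that is not sharp and so cannot locate a critical level. For a \emph{single} harmonic spinor, the sharp bound follows from the refined Kato inequality and the sharp Sobolev inequality. This method goes back to Hijazi \cite{h86}, and it underlies the gap theorem of Gursky, Kelleher, and Streets \cite{gks18} and the zero mode criteria of Frank and Loss \cite{fl22}. It works with the length of one section and does not see multiplicity. To our knowledge, \eqref{main} is new for kernels of dimension two or more.

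The proof is a replacement of a different kind from that of \cite{bk18}. Given $N$ harmonic spinors, we solve one linear Poisson equation, whose source is their pointwise Gram matrix, and write down a connection $\tA$ on a bundle with $2N$ more dimensions. We show in Proposition \ref{curvatureprop} that $\tA$ has the same anti-self-dual curvature as $A$. Its charge is smaller by $N$, so
\begin{equation*}
  \E^+(A)=N+\E^+(\tA)\ge N.
\end{equation*}
The formula for $\tA$ is modeled on the ADHM construction \cite{adhm78,dk90}. When $A$ is an instanton and we use all of its harmonic spinors, $\tA$ is the flat connection from which $A$ is obtained by projection, and our Poisson equation is an identity in the reciprocity theory of Corrigan and Goddard \cite{cg84}. One block of $\tA$ is a matrix form of the ansatz of 't~Hooft and Corrigan--Fairlie \cite{cf77,ahs78}. What is new is that the construction preserves $F_A^-$ when $A$ is not self-dual. The strategy of removing solutions at an exactly known cost in energy also appears in the commutation proof of a sharp Lieb--Thirring inequality by Benguria and Loss \cite{bl00} and in the quaternionic Pl\"ucker formula of Ferus, Leschke, Pedit, and Pinkall \cite{flpp01}. The topological input to Theorem \ref{widththeorem} is classical: Atiyah's form of Bott periodicity \cite{a68}, the classes of Koschorke \cite{k70} as used in \cite{aj78}, and the theory of degeneracy loci and hook Schur functions \cite{p88,br87}.

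Two questions are left open. We do not compute the widths for a fixed group such as $SU(2)$, where we obtain only lower bounds. We also do not show that the sublevel sets of the energy have no homology beyond that which survives in the full space.

We fix notation in Section \ref{preliminaries}. In Section \ref{removalsection}, we construct $\tA$, prove the energy identity, analyze the case of equality, and then prove the main results in Section \ref{mainsection}. Section \ref{supportingsection} contains the supporting lemmas on Schur classes and on localization.

\section{Preliminaries}\label{preliminaries}
We normalize the energy in Section \ref{energysection} and record the spinor algebra that we need in Section \ref{spinorsection}. Section \ref{conformalsection} introduces two constants attached to the metric, and Section \ref{familiessection} defines the width of a homology class. Throughout, $X$ is a closed connected oriented Riemannian four-manifold, connections are smooth and unitary, and dimensions are complex.

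\subsection{Connections and energy}\label{energysection}
Let $A$ be a connection on a Hermitian bundle $E\to X$. For an $\End E$-valued two-form we set $\abs F^2=\sum_{\mu<\nu}\tr F_{\mu\nu}^*F_{\mu\nu}$. Superscripts $\pm$ on a two-form denote its self-dual and anti-self-dual parts.

\begin{definition}
  For $U\subseteq X$, let
  \begin{equation*}
    \E^\pm(A;U)=\frac1{8\pi^2}\int_U\abs{F_A^\pm}^2.
  \end{equation*}
  We write $\E^\pm(A)=\E^\pm(A;X)$. The \emph{energy} of $A$ is $\E(A)=\E^+(A)+\E^-(A)$, and the \emph{charge} of $E$ is $k(E)=\int_X\ch_2(E)$.
\end{definition}

The charge is additive under direct sums, and by Chern--Weil theory
\begin{equation}\label{chernweil}
  \E^+(A)-\E^-(A)=k(E).
\end{equation}

\begin{definition}
  We call $A$ an \emph{instanton} if $F_A^-=0$ and an \emph{anti-instanton} if $F_A^+=0$. We say that $A$ is \emph{split} if it is the orthogonal direct sum of an instanton and an anti-instanton, where either summand may have rank zero.
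\end{definition}

Split connections satisfy the Yang--Mills equations.

\subsection{Spinors}\label{spinorsection}
Suppose that $X$ is spin, and give the half-spinor bundles $S^\pm$ the Levi-Civita connection. Clifford multiplication by a real covector $\alpha$ is a map $\sigma(\alpha)\colon S^-\to S^+$. Given an oriented orthonormal coframe $e^0,\dotsc,e^3$, there are unitary frames of $S^\pm$ in which the matrices $\sigma_\mu=\sigma(e^\mu)$ are the unit quaternions $1,i,j,k$. In particular,
\begin{equation}\label{clifford}
  \sigma_\mu^*\sigma_\nu+\sigma_\nu^*\sigma_\mu=2\delta_{\mu\nu}.
\end{equation}
We sum over repeated indices $\mu,\nu$. The one-form $\vartheta=\sigma_\mu e^\mu$, with values in $\Hom(S^-,S^+)$, is parallel. Summing over cyclic permutations $(a,b,c)$ of $(1,2,3)$, we have
\begin{equation}\label{omega}
  \omega:=\vartheta^*\wedge\vartheta=2\sum\sigma_a(e^0\wedge e^a-e^b\wedge e^c),\qquad
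  \vartheta\wedge\vartheta^*=-2\sum\sigma_a(e^0\wedge e^a+e^b\wedge e^c).
\end{equation}
So $\omega$ is anti-self-dual, $\vartheta\wedge\vartheta^*$ is self-dual, and $\sum_{\mu<\nu}\omega_{\mu\nu}\omega_{\mu\nu}^*=24$ times the identity of $S^-$.

\begin{lemma}\label{algebralemma}
  Let $\alpha$ be a real covector, and let $M\in\End S^+$. Then
  \begin{enumerate}
  \item $(\alpha\wedge\vartheta)^-=\tfrac14\sigma(\alpha)\omega$,\label{alg1}
  \item $(\vartheta\wedge\sigma(\alpha)^*\vartheta)^-=-\tfrac12\sigma(\alpha)\omega$,\label{alg2}
  \item $(\vartheta^*\wedge M\vartheta)^-=\tfrac12(\tr M)\,\omega$, and\label{alg3}
  \item if $c$ is a one-form with values in $\Hom(S^+,E)$ and $c\wedge\vartheta=0$, then $c=0$.\label{alg4}
  \end{enumerate}
  \begin{proof}
    The first two identities are $\operatorname{Spin}(4)$-equivariant, so we may take $\alpha=e^0$. They then follow from $e^0\wedge\vartheta=\sum\sigma_a\,e^0\wedge e^a$ and $\vartheta\wedge\vartheta=2\sum\sigma_a\,e^b\wedge e^c$. The third is clear for scalar $M$. On traceless $M$, its left side defines an equivariant map to $\Lambda^-\otimes\End S^-$. The factor $SU(S^+)$ of $\operatorname{Spin}(4)$ acts trivially on the target and by the adjoint representation on the source, so this map is zero. For the last claim, $c_\mu\sigma_\nu=c_\nu\sigma_\mu$ gives $c_a=c_0\sigma_a$ and then $c_0(\sigma_1\sigma_2-\sigma_2\sigma_1)=0$, so $c_0=0$.
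  \end{proof}
\end{lemma}

The curvature $R_{S^-}$ of $S^-$ has the standard decomposition \cite{ahs78}
\begin{equation}\label{spincurvature}
  R_{S^-}^-=\tfrac1{48}\scal\,\omega+W,\qquad\abs{R_{S^-}^+}^2=\tfrac14\abs{\Ric_0}^2.
\end{equation}
Here $\Ric_0$ is the traceless Ricci tensor, and $W$ is the anti-self-dual Weyl curvature acting on $S^-$, which is pointwise orthogonal to $\omega$. On the unit sphere,
\begin{equation}\label{spherecurvature}
  R_{S^+}=\tfrac14\vartheta\wedge\vartheta^*,\qquad R_{S^-}=\tfrac14\vartheta^*\wedge\vartheta,
\end{equation}
so $S^+$ is an instanton of charge $1$ and $S^-$ is an anti-instanton of charge $-1$.

Since $S^+$ is isomorphic to its dual, we may regard a positive spinor with values in $E$ as a section $\psi$ of $\Hom(S^+,E)$. The Dirac operator is then
\begin{equation*}
  D_A^+\psi=(\nabla_\mu\psi)\sigma_\mu\in\Gamma(\Hom(S^-,E)),
\end{equation*}
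and $D_A^-$ is its adjoint. In the Weitzenb\"ock formula, $D_A^-D_A^+$ differs from $\nabla^*\nabla+\frac14\scal$ by Clifford multiplication by $F_A^+$. Reversing the orientation exchanges all of the signs $\pm$. On $S^4$, the index of $D_A^+$ is $k(E)$, which is \eqref{index}. The Weitzenb\"ock formula shows that an instanton on $S^4$ has $\ker D_A^-=0$ and an anti-instanton has $\ker D_A^+=0$.

\subsection{The conformal Laplacian}\label{conformalsection}
Let $\Delta=d^*d$ on functions, and let $L=\Delta+\frac16\scal$. If $L$ is a positive operator, that is, if $X$ has positive Yamabe constant, then its Green's function is positive. We let $\gamma(X)>0$ be the infimum of the Green's function, so that
\begin{equation}\label{green}
  L^{-1}\phi\ge\gamma(X)\int_X\phi\qquad\text{whenever }\phi\ge0.
\end{equation}
On the unit sphere in $\mathbb R^5$, the Green's function is $(4\pi^2\abs{x-y}^2)^{-1}$, so $\gamma(S^4)=1/16\pi^2$.

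We also need the conformal invariant
\begin{equation}\label{kappa}
  \kappa(X)=-k(S^-)-\frac1{8\pi^2}\int_X\abs W^2=\frac1{16\pi^2}\int_X\left(\tfrac1{24}\scal^2-\tfrac12\abs{\Ric_0}^2\right).
\end{equation}
The two expressions agree by \eqref{chernweil} and \eqref{spincurvature}. We have $\kappa(S^4)=1$.

\subsection{Families of connections}\label{familiessection}
Fix a point $\infty\in S^4$. Let $\B_{k,r}$ be the space of connections of rank $r$ and charge $k$ on $S^4$, together with a unitary frame at $\infty$, modulo isomorphism, with the $C^\infty$ topology. Reversing the orientation if necessary, we assume that $k\ge0$.

\begin{definition}
  The \emph{width} of a nonzero class $z\in H_d(\B_{k,r};\Z)$ is the infimum, over all singular cycles representing $z$, of the maximum of $\E$ on the cycle.
\end{definition}

The space $\B_{k,r}$ has the weak homotopy type of a component of $\Omega^4BU(r)$ \cite{aj78,dk90}. The operators $D_A^+$ form a Fredholm family over it, whose index defines a map $\ind\colon\B_{k,r}\to BU$. By Atiyah's theorem \cite{a68,aj78}, this map is the stabilization map to a component of $\Omega^4BU$ followed by the Bott equivalence. Since $BU(r)\to BU$ is $(2r+1)$-connected,
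\begin{equation}\label{bott}
  \ind_*\colon H_d(\B_{k,r};\Z)\to H_d(BU;\Z)\text{ is an isomorphism for }d\le2r-4.
\end{equation}

The Schur classes $s_\lambda\in H^{2\abs\lambda}(BU;\Z)$, indexed by partitions $\lambda$, form a basis of the cohomology. If $V$ and $V'$ are vector bundles with Chern roots $x$ and $y$, then \cite[Chapter I]{m95}
\begin{equation}\label{supersymmetric}
  s_\lambda(V-V')=\sum_{\zeta\subseteq\lambda}(-1)^{\abs\lambda-\abs\zeta}s_\zeta(x)\,s_{\lambda^t/\zeta^t}(y),
\end{equation}
where $\lambda^t$ is the transposed partition.

\begin{definition}
  With $k$ fixed, the \emph{depth} of $\lambda$ is the largest $j\ge0$ such that the diagram of $\lambda$ contains the rectangle with $k+j$ rows and $j$ columns. Thus $\lambda$ has depth at most $j$ if and only if $\lambda_{k+j+1}\le j$.
\end{definition}

\section{Removing harmonic spinors}\label{removalsection}
We construct the connection $\tA$ in Section \ref{transformsection} and compute its energy in Section \ref{identitysection}. We do so for arbitrary spinors, harmonic or not, because we will later need to cut spinors off. In Section \ref{equalitysection}, we determine when $\tA$ is an anti-instanton. The main results follow in Section \ref{mainsection}, with the help of the lemmas of Section \ref{supportingsection}. Until then, we assume that $X$ is spin and that $L$ is positive.

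\subsection{The transformed connection}\label{transformsection}
Let $Q=\C^N\otimes S^-$. In the formulas below, $N\times N$ matrices act on the factor $\C^N$ and so commute with $\sigma_\mu$, $\vartheta$, and $\omega$. A star denotes the adjoint with respect to the standard metrics on $\C^N$, $S^\pm$, and $E$.

\begin{lemma}\label{ansatzlemma}
  Let $f$ be a smooth function on $X$ with values in the positive definite Hermitian $N\times N$ matrices, and set
  \begin{equation*}
    \xi=-\tfrac12(\partial_\mu f)f^{-1}\sigma_\mu^*,\qquad\theta=\xi\vartheta.
  \end{equation*}
  Then the connection $\nabla+\theta$ on $Q$ is unitary for the Hermitian metric $h=f^{-1}$, and its curvature $F_\theta$ satisfies
  \begin{equation*}
    F_\theta^-=\tfrac18(Lf)f^{-1}\omega+W.
  \end{equation*}
  \begin{proof}
    We have $h\theta=\frac12(\partial_\mu h)\sigma_\mu^*\vartheta$, so \eqref{clifford} gives $h\theta+\theta^*h=dh$. This is the condition for the connection to be unitary.

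    Next, $F_\theta=R_{S^-}+(\nabla_\nu\xi)\,e^\nu\wedge\vartheta+\xi\vartheta\wedge\xi\vartheta$. Write $f_\mu=(\partial_\mu f)f^{-1}$. The Hessian of $f$ is symmetric, so by \eqref{clifford} and Lemma \ref{algebralemma}\eqref{alg1},
    \begin{equation*}
      \bigl((\nabla_\nu\xi)\,e^\nu\wedge\vartheta\bigr)^-=\tfrac14(\nabla_\nu\xi)\sigma_\nu\omega=\tfrac18(\Delta f)f^{-1}\omega+\tfrac18f_\mu f_\nu\,\sigma_\mu^*\sigma_\nu\omega.
    \end{equation*}
    By Lemma \ref{algebralemma}\eqref{alg2},
    \begin{equation*}
      (\xi\vartheta\wedge\xi\vartheta)^-=\tfrac14f_\mu f_\nu\,\sigma_\mu^*(\vartheta\wedge\sigma_\nu^*\vartheta)^-=-\tfrac18f_\mu f_\nu\,\sigma_\mu^*\sigma_\nu\omega.
    \end{equation*}
    The quadratic terms cancel, even though the $f_\mu$ do not commute. Adding \eqref{spincurvature} gives the result.
  \end{proof}
\end{lemma}

Now let $A$ be a connection on $E$, and let $\psi_1,\dotsc,\psi_N$ be linearly independent smooth positive spinors. We assemble them into a bundle map $\Psi\colon\C^N\otimes S^+\to E$, and we write $D\Psi=(\nabla_\mu\Psi)\sigma_\mu\colon Q\to E$. The partial traces
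\begin{equation*}
  \rho=\tr_{S^+}\Psi^*\Psi,\qquad\eta=\tr_{S^-}(D\Psi)^*(D\Psi)
\end{equation*}
are the pointwise Gram matrices of the $\psi_j$ and of the $D_A^+\psi_j$. Let $f$ be the Hermitian matrix-valued solution of
\begin{equation}\label{poisson}
  Lf=4\rho.
\end{equation}
For $c\in\C^N$, the function $c^*\rho c=\abs{\sum c_j\psi_j}^2$ is nonnegative, so \eqref{green} gives
\begin{equation}\label{flower}
  c^*fc\ge4\gamma(X)\norm{\textstyle\sum c_j\psi_j}_{L^2}^2.
\end{equation}
In particular, $f$ is positive definite everywhere, although $\rho$ need not be.

\begin{definition}
  Let $\tE=E\oplus Q$ be the orthogonal direct sum, where $Q$ has the metric $f^{-1}$. The \emph{transform} of $A$ along $\psi_1,\dotsc,\psi_N$ is the connection $\tA$ on $\tE$ given by
  \begin{equation*}
    \nabla_\tA=\begin{pmatrix}\nabla_A&\beta\\-\beta^\dagger&\nabla+\theta\end{pmatrix},\qquad\beta=\Psi f^{-1}\vartheta,\qquad\beta^\dagger=\vartheta^*\Psi^*.
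  \end{equation*}
\end{definition}

Since $\beta^\dagger=f\beta^*$ is the adjoint of $\beta$ for the chosen metric on $Q$, the connection $\tA$ is unitary.

\begin{proposition}\label{curvatureprop}
  The anti-self-dual curvature of the transform is
  \begin{equation*}
    F_\tA^-=\begin{pmatrix}F_A^-&\Xi\\-\Xi^\dagger&W\end{pmatrix},\qquad\Xi=\tfrac14(D\Psi)f^{-1}\omega,
  \end{equation*}
  where $\Xi^\dagger=f\,\Xi^*$.
  \begin{proof}
    The upper left block of $F_\tA$ is $F_A-\beta\wedge\beta^\dagger$. The form $\beta\wedge\beta^\dagger=\Psi f^{-1}(\vartheta\wedge\vartheta^*)\Psi^*$ is self-dual by \eqref{omega}, so it does not contribute.

    The lower right block is $F_\theta-\vartheta^*\wedge\Psi^*\Psi f^{-1}\vartheta$. By Lemmas \ref{ansatzlemma} and \ref{algebralemma}\eqref{alg3}, its anti-self-dual part is
    \begin{equation*}
      \tfrac18(Lf)f^{-1}\omega+W-\tfrac12\rho f^{-1}\omega,
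    \end{equation*}
    which equals $W$ by \eqref{poisson}.

    The upper right block is $\nabla_\nu(\Psi f^{-1})\,e^\nu\wedge\vartheta+\Psi f^{-1}\vartheta\wedge\xi\vartheta$. By Lemma \ref{algebralemma}\eqref{alg1} and \eqref{alg2}, its anti-self-dual part is
    \begin{equation*}
      \tfrac14\nabla_\nu(\Psi f^{-1})\sigma_\nu\omega+\tfrac14\Psi f^{-1}(\partial_\nu f)f^{-1}\sigma_\nu\omega=\tfrac14(\nabla_\nu\Psi)f^{-1}\sigma_\nu\omega=\Xi.
    \end{equation*}
    The remaining block is determined by unitarity.
  \end{proof}
\end{proposition}

\subsection{The energy identity}\label{identitysection}
Proposition \ref{curvatureprop} computes half of the energy of $\tA$. Topology supplies the other half.

\begin{theorem}\label{identitytheorem}
  The transform of $A$ along $\psi_1,\dotsc,\psi_N$ satisfies
  \begin{equation*}
    \E^+(\tA)=\E^+(A)-N\kappa(X)+\frac3{8\pi^2}\int_X\tr(f^{-1}\eta).
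  \end{equation*}
  \begin{proof}
    Each off-diagonal block of $F_\tA^-$ has squared norm
    \begin{equation*}
      \sum_{\mu<\nu}\tr\bigl(\Xi_{\mu\nu}f\,\Xi_{\mu\nu}^*\bigr)=\tfrac{24}{16}\tr\bigl((D\Psi)f^{-1}(D\Psi)^*\bigr)=\tfrac32\tr(f^{-1}\eta).
    \end{equation*}
    The lower right block acts as $W$ on $S^-$ and as the identity on $\C^N$, so it has squared norm $N\abs W^2$. Hence
    \begin{equation*}
      \E^-(\tA)=\E^-(A)+\frac N{8\pi^2}\int_X\abs W^2+\frac3{8\pi^2}\int_X\tr(f^{-1}\eta).
    \end{equation*}
    Adding $k(\tE)=k(E)+Nk(S^-)$ and using \eqref{chernweil} and \eqref{kappa} gives the identity.
  \end{proof}
\end{theorem}

\begin{corollary}\label{inequalitycorollary}
  Suppose that $\psi_1,\dotsc,\psi_N$ are supported in a closed set $U\subseteq X$ and satisfy $\norm{\sum c_j\psi_j}_{L^2}\ge\abs c$ for all $c\in\C^N$. Then
  \begin{equation*}
    N\kappa(X)\le\E^+(A;U)+\frac3{32\pi^2\gamma(X)}\sum_{j=1}^N\norm{D_A^+\psi_j}_{L^2}^2.
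  \end{equation*}
  In particular, $\kappa(X)\dim\ker D_A^+\le\E^+(A)$.
  \begin{proof}
    Outside $U$ we have $\beta=0$, so $\tA$ has $A$ as a direct summand there. Thus $\E^+(\tA)\ge\E^+(A;X\setminus U)$. By \eqref{flower}, $\tr(f^{-1}\eta)\le(4\gamma(X))^{-1}\tr\eta$. Substituting these two bounds into Theorem \ref{identitytheorem} proves the inequality. For the last claim, take an orthonormal basis of the kernel.
  \end{proof}
\end{corollary}

\subsection{The case of equality}\label{equalitysection}
On the sphere, equality forces the transform to be an anti-instanton. We show that $Q$ then lies in a flat summand of $\tE$.

\begin{proposition}\label{equalityprop}
  If $A$ is a connection on the round sphere with $\dim\ker D_A^+=\E^+(A)$, then $A$ is split.
  \begin{proof}
    If the kernel is zero, then $A$ is an anti-instanton. Otherwise, let $\tA$ be the transform of $A$ along a basis of the kernel. Theorem \ref{identitytheorem} gives $F_\tA^+=0$, and so Proposition \ref{curvatureprop} gives
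    \begin{equation}\label{equalitycurvature}
      F_\tA=F_A^-\oplus0.
    \end{equation}
    Let $\iota\colon\C^N\otimes S^-\to\tE$ be the inclusion. We differentiate it using $\tA$ on the target and the Levi-Civita connection on the source, obtaining
    \begin{equation*}
      \nabla\iota=\beta+\iota\theta=b\vartheta,\qquad\text{where }b=\Psi f^{-1}+\iota\xi\colon\C^N\otimes S^+\to\tE.
    \end{equation*}
    Applying the exterior covariant derivative gives $F_\tA\iota-\iota R_{S^-}=\nabla b\wedge\vartheta$. By \eqref{equalitycurvature} and \eqref{spherecurvature}, this says that $(\nabla b+\frac14\iota\vartheta^*)\wedge\vartheta=0$. By Lemma \ref{algebralemma}\eqref{alg4}, $\nabla b=-\frac14\iota\vartheta^*$.

    The equations for $\nabla\iota$ and $\nabla b$ say that the map $(b,\iota)\colon\C^N\otimes(S^+\oplus S^-)\to\tE$ is parallel when $S^+\oplus S^-$ carries the connection
    \begin{equation*}
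      \nabla+\begin{pmatrix}0&\vartheta\\-\frac14\vartheta^*&0\end{pmatrix}.
    \end{equation*}
    This connection is flat by \eqref{spherecurvature}. Hence the image of $(b,\iota)$ is an $\tA$-parallel subbundle $T\supseteq Q$ on which $F_\tA$ vanishes.

    The complement $T^\perp$ is $\tA$-parallel and is contained in $E$. Therefore $\tA$ and $A$ agree on its sections, so $T^\perp$ is $A$-parallel and $A$ restricts to an anti-instanton on it. Its orthogonal complement in $E$ is $T\cap E$, which is then also $A$-parallel. By \eqref{equalitycurvature}, $F_A^-$ vanishes on $T\cap E$, so $A$ restricts to an instanton there.
  \end{proof}
\end{proposition}

\subsection{The main results}\label{mainsection}
We begin with the sharp bound on the sphere.

\begin{theorem}\label{spheretheorem}
  Let $A$ be a unitary connection on a Hermitian vector bundle of any rank over the round unit sphere $S^4$. Then
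  \begin{equation*}
    \dim\ker D_A^+\le\E^+(A)\qquad\text{and}\qquad\dim\ker D_A^-\le\E^-(A).
  \end{equation*}
  Equality holds in one of these inequalities if and only if it holds in both, and this happens if and only if $A$ is split. Moreover, the eigenvalues $\tau_1\le\tau_2\le\dotsb$ of $D_A^-D_A^+$ satisfy
  \begin{equation}\label{riesz}
    \sum_j\left(1-\tfrac32\tau_j\right)_+\le\E^+(A).
  \end{equation}
  \begin{proof}
    Apply Corollary \ref{inequalitycorollary} to an orthonormal basis of eigenspinors for the eigenvalues below $\frac23$. Since $\kappa(S^4)=1$ and $\gamma(S^4)=1/16\pi^2$, we obtain \eqref{riesz}, which contains the first inequality. By \eqref{index}, the two inequalities have the same defect. If the defect is zero, then $A$ is split by Proposition \ref{equalityprop}. Conversely, if $A$ is split, then the positive harmonic spinors are those of its instanton summand. Their number is the charge of that summand, which is $\E^+(A)$.
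  \end{proof}
\end{theorem}

The inequality of Corollary \ref{inequalitycorollary} is preserved under $L^2_1$ limits of connections and spinors. So the inequalities of Theorem \ref{spheretheorem} also hold for $L^2_1$ connections, the class used in \cite{bk18}.

For symmetric connections, the theorem strengthens the topological bound $\E(A)\ge\abs{k(E)}$ by removing the cancellation between different representations.

\begin{corollary}
  Let $\Gamma$ be a closed subgroup of $\operatorname{Spin}(5)$, let $E\to S^4$ be a $\Gamma$-equivariant Hermitian bundle, and write the equivariant index of the Dirac operator as $\sum m_VV$, summed over the irreducible representations of $\Gamma$. Then every invariant connection $A$ on $E$ satisfies $\E(A)\ge\sum\abs{m_V}\dim V$.
  \begin{proof}
    The representation $V$ occurs at least $\abs{m_V}$ times in $\ker D_A^+\oplus\ker D_A^-$.
  \end{proof}
\end{corollary}

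We can now compute the min-max values.

\begin{theorem}\label{widththeorem}
  Let $k\ge0$, and let $z\in H_d(\B_{k,r};\Z)$.
  \begin{enumerate}
  \item In every rank $r$, if $\pair{s_\lambda}{\ind_*z}\ne0$ for some partition $\lambda$ of depth $j$, then $\width(z)\ge k+2j$.
  \item Suppose that $r\ge4(k+d+1)$ and $z\ne0$. Let $j$ be the greatest depth of a partition $\lambda$ with $\pair{s_\lambda}{\ind_*z}\ne0$. Then
    \begin{equation*}
      \width(z)=k+2j.
    \end{equation*}
    The class $z$ is represented by a cycle consisting of split connections of energy $k+2j$, and every cycle that realizes the width contains such a connection.
  \end{enumerate}
  \begin{proof}
    We view a cycle representing $z$ as a map from a finite complex to $\B_{k,r}$. If $j\ge1$ and every connection in the cycle had $\dim\ker D_A^-\le j-1$, then $s_\lambda$ would vanish on the cycle by Lemma \ref{vanishinglemma}. So, for any $j\ge0$, the cycle contains a connection $A$ with $\dim\ker D_A^-\ge j$. By Theorem \ref{spheretheorem},
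    \begin{equation*}
      \E(A)=k+2\E^-(A)\ge k+2j,
    \end{equation*}
    and equality implies that $A$ is split. This proves the first part and the last claim of the second part.

    In the second part, $\ind_*z\ne0$ by \eqref{bott}, so $d$ is even and $j$ is well-defined. We have $j^2\le d/2$. Set $p=k+j$ and $n=p+d/2$, so that $4n\le r$. For $(V,V')$ in $Y=\Gr_p(\C^n)\times\Gr_j(\C^n)$, consider the bundle
    \begin{equation*}
      (V\otimes S^+)\oplus(V^\perp\otimes\C^2)\oplus(V'\otimes S^-)\oplus(V'^\perp\otimes\C^2)\oplus\C^{r-4n},
    \end{equation*}
    with the Levi-Civita connection on $S^\pm$ and the product connection on the other factors. Fixed frames of $S^\pm$ at $\infty$ and the decompositions $V\oplus V^\perp=V'\oplus V'^\perp=\C^n$ identify the fiber at $\infty$ with $\C^r$. We obtain a map $Y\to\B_{k,r}$ whose image consists of split connections of energy $p+j=k+2j$.

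    The instanton $S^+$ has one positive harmonic spinor, the anti-instanton $S^-$ has one negative harmonic spinor, and there are no others. So the index bundle of this family is the difference $V-V'$ of the tautological bundles. By Lemma \ref{realizationlemma}, some class in $H_d(Y;\Z)$ has the same image as $z$ in $H_d(BU;\Z)$. By \eqref{bott}, its image in $H_d(\B_{k,r};\Z)$ is $z$.
  \end{proof}
\end{theorem}

Counting partitions by depth, we see that in this range the rank of the subgroup of classes of degree $d$ and width at most $k+2j$ exceeds that for $k+2j-2$ by the coefficient of $t^d$ in
\begin{equation*}
  t^{2j(k+j)}\prod_{i=1}^{k+j}\frac1{1-t^{2i}}\prod_{i=1}^j\frac1{1-t^{2i}}.
\end{equation*}
This is the contribution that a perfect Morse--Bott function would receive from a critical set $BU(k+j)\times BU(j)$ of index $2j(k+j)$.

Finally, we remove all assumptions on the metric and the topology. Recall that every closed oriented four-manifold has a spin$^c$ structure.

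\begin{theorem}\label{generaltheorem}
  Let $X$ be a closed oriented Riemannian four-manifold with a fixed spin$^c$ structure and spin$^c$ connection. For every rank $r$ and every $\epsilon>0$, there is a constant $C_\epsilon$ such that every unitary connection $A$ on every Hermitian bundle of rank $r$ over $X$ satisfies
  \begin{equation*}
    \dim\ker D_A^\pm\le(1+\epsilon)\,\E^\pm(A)+C_\epsilon.
  \end{equation*}
  \begin{proof}
    It suffices to treat $D=D_A^+$ and small $\epsilon$. On a small ball, $D$ is the spin Dirac operator coupled to the tensor product of $A$ with a square root of the determinant connection. The curvature of this product is globally defined and differs from $F_A$ by a fixed form, so its self-dual energy is at most $(1+\epsilon)\E^+(A)+C_\epsilon$. We use spin structures only on small balls, so we may write the proof as though $X$ were spin. Constants denoted by $C$ are independent of $\epsilon$ and $A$, and norms are $L^2$ or Hilbert--Schmidt norms.

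    We first find a range of scales containing few eigenvalues. Let $t_0$ be given by Lemma \ref{locallemma}, and let $n(m)$ be the number of eigenvalues of $D^*D$ that are at most $m^2$. Set $K=\epsilon^{-5}$ and $J=\lceil\epsilon^{-3}\rceil$. Applying Lemma \ref{clrlemma} at $K^J\max(1,t_0^{-1})$, we find that one of the $J$ numbers $m=K^l\max(1,t_0^{-1})$, $0\le l<J$, satisfies
    \begin{equation}\label{gap}
      q:=n(Km)-n(m)\le C\epsilon^3\E^+(A)+C_\epsilon.
    \end{equation}
    Let $P$ be the spectral projection of $D^*D$ for $[0,m^2]$, and let $n=n(m)\ge\dim\ker D$. Set $t=(\sqrt Km)^{-1}\le t_0$. Let $\chi_i$ and $\tilde\chi_i$ be the cutoff functions given by Lemma \ref{cutofflemma} for the measure $\tr P(x,x)\,dx$, which has mass $n$.

    Next, we show that multiplication by $\chi_i$ almost preserves the range of $P$. Let $e_i=\norm{(1-P)\chi_iP}_\HS^2$ and $e=\sum e_i$. Since $\sum\chi_i^2\le1$, the eigenvalues in $(m^2,K^2m^2]$ contribute at most $q$ to $e$. Estimating the contribution of the larger eigenvalues using $D$, we obtain
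    \begin{equation}\label{leak}
      e\le q+\frac1{K^2m^2}\sum_i\norm{D\chi_iP}_\HS^2\le q+\frac C{K^2m^2}\left(m^2+\frac1{\epsilon^2t^2}\right)n\le q+C\epsilon^3n.
    \end{equation}

    The operator $T_i=P\chi_iP$ on the range of $P$ has spectrum in $[0,1]$. Let $V_i$ be the span of its eigenvectors with eigenvalue at least $\frac12$, and let $N_i=\dim V_i$. We have $\sum\tr T_i\le n$, so $\sum N_i\le2n$. We also have $\tr T_i^2=\norm{\chi_iP}_\HS^2-e_i$ and $\sum\norm{\chi_iP}_\HS^2\ge(1-C\epsilon)n$. On $[0,1]$, the polynomial $2\tau^2-\tau$ is bounded above by the indicator function of $[\frac12,1]$, so
    \begin{equation}\label{count}
      \sum_iN_i\ge\sum_i(2\tr T_i^2-\tr T_i)\ge(1-C\epsilon)n-2e.
    \end{equation}

    Most elements of $V_i$ are concentrated on $\supp\chi_i$. Indeed, if $T_i\psi=\tau\psi$ with $\tau\ge\frac12$, then $(1-P)\chi_i\psi=-\tau\psi$ outside $\supp\chi_i$. Thus the Hermitian form
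    \begin{equation*}
      M_i(\psi)=\int_{X\setminus\supp\chi_i}\abs\psi^2
    \end{equation*}
    has trace at most $4e_i$ on $V_i$. Diagonalize $M_i$ in an orthonormal basis of $V_i$, and discard the basis vectors with $M_i>\frac12$. At least $N_i-8e_i$ vectors $\psi_j$ remain, and $\norm{\tilde\chi_i\psi}^2\ge\frac12\norm\psi^2$ on their span. Since $d\tilde\chi_i$ vanishes on $\supp\chi_i$,
    \begin{equation*}
      t^2\sum_j\norm{D(\tilde\chi_i\psi_j)}^2\le2t^2m^2N_i+C\epsilon^{-2}e_i=2K^{-1}N_i+C\epsilon^{-2}e_i.
    \end{equation*}
    Applying Lemma \ref{locallemma} to the spinors $\tilde\chi_i\psi_j$ gives
    \begin{equation*}
      (1-\epsilon)(N_i-8e_i)\le\E^+(A;\supp\tilde\chi_i)+CK^{-1}N_i+C\epsilon^{-2}e_i.
    \end{equation*}
    The supports of the $\tilde\chi_i$ are disjoint. Summing over $i$ and using \eqref{count}, \eqref{leak}, and \eqref{gap}, we conclude that
    \begin{equation*}
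      (1-C\epsilon)n\le\E^+(A)+C\epsilon^{-2}e\le(1+C\epsilon)\E^+(A)+C\epsilon n+C_\epsilon.
    \end{equation*}
    Rearranging and renaming $\epsilon$ proves the theorem.
  \end{proof}
\end{theorem}

For $r\ge2$, the leading coefficient cannot be taken below one on any $X$. Grafting $k$ sufficiently concentrated instantons into the trivial bundle gives a connection with $\E^-\le1$, hence with $\E^+\le k+1$, and the index of its Dirac operator is $k$ plus a constant.

\section{Schur classes and localization}\label{supportingsection}
It remains to prove the lemmas used in Section \ref{mainsection}. Section \ref{schursection} contains the two topological facts needed for Theorem \ref{widththeorem}. They are versions of known results \cite{k70,p88,br87}, and we include the short proofs. Section \ref{localizationsection} contains the estimates needed for Theorem \ref{generaltheorem}.

\subsection{Schur classes of an index bundle}\label{schursection}
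Fix $k,j\ge0$, and set $p=k+j$.

\begin{lemma}\label{vanishinglemma}
  Let $D$ be a continuous family of Fredholm operators of index $k$ over a finite complex $Z$, all of whose cokernels have dimension at most $j$. Then $s_\lambda(\ind D)=0$ for every partition $\lambda$ of depth greater than $j$.
  \begin{proof}
    Choose a bundle map $\phi$ from a trivial bundle $\C^w$ to the target of $D$ such that $D\oplus\phi$ is surjective at each point. Then $V=\ker(D\oplus\phi)$ is a vector bundle of rank $k+w$, and $\ind D=V-\C^w$. The kernel of the projection $V\to\C^w$ is $\ker D$, which has dimension at most $p$.

    Combining this projection with an embedding of $V$ in a trivial bundle $\C^n$, we embed $V$ in $\C^n\oplus\C^w$. This defines a map $Z\to\Gr_{k+w}(\C^{n+w})$ that pulls the tautological bundle back to $V$. Its image misses the closed set
    \begin{equation*}
      \Omega=\{U:\dim(U\cap\C^n)\ge p+1\}.
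    \end{equation*}
    For a flag containing $\C^n$, the set $\Omega$ is the Schubert variety of the rectangle with $p+1$ rows and $j+1$ columns, and it is empty if this rectangle is too large for the Grassmannian.

    Now let $\lambda$ contain this rectangle. If $\lambda$ is too large for the Grassmannian, then $s_\lambda$ of the tautological bundle is zero. Otherwise, this class is, up to sign, Poincar\'e dual to the Schubert variety $\Omega_\lambda\subseteq\Omega$ \cite[Section 9.4]{f97}, so it restricts to zero on the complement of $\Omega$. In either case $s_\lambda(V)=0$.
  \end{proof}
\end{lemma}

\begin{lemma}\label{realizationlemma}
  Let $d$ be even, let $n\ge p+d/2$, and let $Y=\Gr_p(\C^n)\times\Gr_j(\C^n)\to BU$ classify the difference $V-V'$ of the tautological bundles. The image of $H_d(Y;\Z)$ in $H_d(BU;\Z)$ consists of the classes that pair to zero with every $s_\lambda$ of depth greater than $j$.
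  \begin{proof}
    By the bound on $n$, the group $H^d(Y;\Z)$ consists of the integer polynomials of degree $d/2$ that are symmetric in $x_1,\dotsc,x_p$ and in $y_1,\dotsc,y_j$. The class $s_\lambda$ pulls back to \eqref{supersymmetric}, in which only those $\zeta$ with at most $p$ rows contribute.

    If $\lambda_{p+1}>j$, then each skew shape $\lambda^t/\zeta^t$ that occurs has a column longer than $j$, so the pullback is zero. Suppose instead that $\lambda_{p+1}\le j$, and write $\lambda_\mathrm{top}=(\lambda_1,\dotsc,\lambda_p)$ and $\lambda_\mathrm{bot}=(\lambda_{p+1},\lambda_{p+2},\dotsc)$. In the lexicographic order with $x_1>\dotsb>x_p>y_1>\dotsb>y_j$, the leading term of \eqref{supersymmetric} comes from $\zeta=\lambda_\mathrm{top}$ and equals
    \begin{equation*}
      \pm\,x^{\lambda_\mathrm{top}}\,y^{\lambda_\mathrm{bot}^t}.
    \end{equation*}
    This monomial determines $\lambda$. By triangularity with respect to the monomial symmetric polynomials, the pullbacks of the $s_\lambda$ of depth at most $j$ form part of a $\Z$-basis of $H^d(Y;\Z)$. So there is a class in $H_d(Y;\Z)$ that takes any prescribed integer values on them.
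  \end{proof}
\end{lemma}

\subsection{Localization}\label{localizationsection}
We first transplant Corollary \ref{inequalitycorollary} to small balls in an arbitrary $X$.

\begin{lemma}\label{locallemma}
  There is a constant $C$ such that for every $\epsilon>0$ there exists $t_0>0$ with the following property. Let $t\le t_0$, and let $\psi_1,\dotsc,\psi_N$ be smooth positive spinors supported in a closed subset $U$ of a ball of radius $t$ in $X$, with $\norm{\sum c_j\psi_j}_{L^2}^2\ge\frac12\abs c^2$ for all $c\in\C^N$. Then, for every connection $A$,
  \begin{equation*}
    (1-\epsilon)N\le\E^+(A;U)+Ct^2\sum_j\norm{D_A^+\psi_j}_{L^2}^2.
  \end{equation*}
  \begin{proof}
    Fix a metric $g_*$ on $S^4$ that is conformal to the round metric and contains an isometric copy of the Euclidean ball of radius $3$. Let $g$ be the metric of $X$, and let $x$ be the center of the given ball. Using normal coordinates and a cutoff function, we construct a metric $g_{x,t}$ on $S^4$ that equals $t^{-2}g$ on the ball of radius $2$ and converges smoothly to $g_*$ as $t\to0$, uniformly in $x$.

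    For small $t$, the conformal Laplacian of $g_{x,t}$ is positive. Since $\kappa$ is conformally invariant, $\kappa(S^4,g_{x,t})\ge1-\epsilon$. Also, $\gamma(S^4,g_{x,t})$ is bounded below by a positive constant depending only on $g_*$. Indeed, if $Lu=\phi\ge0$, then $u\ge0$, and the weak Harnack inequality \cite[Theorem 8.18]{gt01} gives $\inf u\ge c\int u$, while $\int\phi=\frac16\int\scal\cdot u\le C\int u$.

    The bundle is trivial over the ball, so we can extend $A$ from a neighborhood of $U$ to all of $S^4$. We now apply Corollary \ref{inequalitycorollary} to the spinors $\sqrt2\,t^2\psi_j$. The energy $\E^+(A;U)$ is scale invariant, and rescaling the Dirac operator produces the factor $t^2$.
  \end{proof}
\end{lemma}

We also need a crude count of eigenvalues. This is the Cwikel--Lieb--Rozenblum inequality \cite{bb90}, which we prove by the method of Rumin and Frank \cite{r11,f14}.

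\begin{lemma}\label{clrlemma}
  There is a constant $C$, depending only on $X$ and the rank of $E$, such that for $m\ge1$ the number $n$ of eigenvalues of $D_A^-D_A^+$ in $[0,m^2]$ is at most $C(\E^+(A)+m^4)$.
  \begin{proof}
    Let $H=\nabla^*\nabla+1$ on positive spinors, and let $\Pi_\tau$ be its spectral projection for $[1,\tau]$. The heat kernel of $\nabla^*\nabla$ is dominated by the scalar heat kernel \cite{hsu80}, so $\tr\Pi_\tau(x,x)\le C\tau^2$. Integrating by parts in $\tau$ gives $\tr(\Pi_\tau H^{-1})(x,x)\le C_1\tau$.

    Choose a basis $\phi_1,\dotsc,\phi_n$ for the span of the eigenspinors in question such that the $H^{1/2}\phi_j$ are orthonormal, and let $u=\sum\abs{\phi_j}^2$. By Bessel's inequality, $\sum\abs{\Pi_\tau\phi_j}^2\le C_1\tau$ pointwise. Hence
    \begin{equation*}
      n=\int_X\int_0^\infty\sum_j\abs{(1-\Pi_\tau)\phi_j}^2d\tau\ge\int_X\int_0^\infty\left(\sqrt u-\sqrt{C_1\tau}\right)_+^2d\tau=\frac1{6C_1}\int_Xu^2.
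    \end{equation*}
    On the other hand, the Weitzenb\"ock formula gives
    \begin{equation*}
      n=\sum_j\pair{H\phi_j}{\phi_j}_{L^2}\le C\int_X\left(m^2+\abs{F_A^+}\right)u\le C\left(\E^+(A)+m^4\right)^{1/2}\norm u_{L^2}.
    \end{equation*}
    Combining the two inequalities proves the lemma.
  \end{proof}
\end{lemma}

Finally, we cut $X$ into small cells whose boundaries carry little of a given measure.

\begin{lemma}\label{cutofflemma}
  There is a constant $C$, depending only on $X$, with the following property. For every finite measure $\nu$ on $X$, every $t\le1$, and every $\epsilon<\frac14$, there are finitely many smooth functions $\chi_i,\tilde\chi_i\colon X\to[0,1]$ such that
  \begin{enumerate}
  \item the supports of the $\tilde\chi_i$ are disjoint, and each lies in a ball of radius $t$,
  \item $\tilde\chi_i=1$ on a neighborhood of $\supp\chi_i$,
  \item $\abs{d\chi_i},\abs{d\tilde\chi_i}\le C/(\epsilon t)$, and
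  \item $\sum_i\nu(\{\chi_i=1\})\ge(1-C\epsilon)\nu(X)$.
  \end{enumerate}
  \begin{proof}
    Let $x_1,x_2,\dotsc$ be a maximal $t/4$-separated set. For $R\in(t/4,t/2)$, the cells $U_i=B(x_i,R)\setminus\bigcup_{l<i}B(x_l,R)$ partition $X$. Let $\Sigma_R$ be the set of points $y$ such that $\abs{d(y,x_l)-R}\le\epsilon t$ for some $l$. Each $y$ is within distance $t$ of a bounded number of the $x_l$, so it lies in $\Sigma_R$ for a set of $R$ of length at most $C\epsilon t$. By Fubini's theorem, we can choose $R$ with $\nu(\Sigma_R)\le C\epsilon\,\nu(X)$. If $y\notin\Sigma_R$, then $B(y,\epsilon t)$ lies in a single cell. We obtain $\chi_i$ and $\tilde\chi_i$ by smoothing suitable functions of the distance to $X\setminus U_i$, taking $\chi_i=1$ where this distance is at least $\epsilon t$.
  \end{proof}
\end{lemma}

\end{document}
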